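\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\flags}{\mathcal{B}}
\newcommand{\hecke}{\mathcal{H}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\title[Deligne--Lusztig varieties and chromatic functions]{Hodge--Riemann relations for Deligne--Lusztig varieties, and chromatic symmetric functions}
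\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The chromatic quasisymmetric function of a Dyck graph, like the character of any Kazhdan--Lusztig basis element for $S_n$, describes the cohomology of a Deligne--Lusztig variety for $GL_n(\bF_q)$. For $q\geq n$ we prove the Hodge--Riemann relations on all of these varieties, with respect to natural polarizations. In the smooth case this is Grothendieck's Hodge standard conjecture, which Ito had proved for the variety underlying the $q$-Klyachko algebra. The proof lets $q$ vary through real values. The same varieties yield a weak form of Haiman's conjecture on monomial characters for every permutation. Haiman's conjecture itself is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a Dyck path, and let $X_D(x,t)=\sum_\lambda c^D_\lambda(t)\,e_\lambda$ be the chromatic quasisymmetric function~\cite{ShWa} of its Dyck graph on $[n]$. Research on $X_D$ has centred on two properties. One is positivity: Hikita~\cite{Hik} proved the Stanley--Stembridge conjecture, and OpenAI~\cite{OAI} showed that $c_\lambda^D\in\bN[t]$. The other is unimodality, which for the Schur coefficients comes from the Hodge theory of a complex Hessenberg variety~\cite{BC,GP}. Haiman~\cite{Hai} conjectured that positivity and unimodality extend from Dyck paths to all Kazhdan--Lusztig basis elements. McNulty has proved this for hooks~\cite{McN1} and verified it for $n\leq10$~\cite{McN2}.

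Nadeau and Tewari~\cite{NT22} derived Guay-Paquet's linear relation among the $X_D$ from the $q$-Klyachko algebra. The defining relations of that algebra hold among divisors on a variety over $\bF_q$~\cite{NT21}, and this variety belongs to a family that accounts for all the functions above. Let $\flags$ be the variety of complete flags in $\overline{\bF}_q^{\,n}$, and let $F$ be the Frobenius map. For $w_1,\dots,w_r\in S_n$, put
\[
Y(w_1,\dots,w_r)=\{(E_0,\dots,E_r)\in\flags^{r+1}\mid \mathrm{pos}(E_{j-1},E_j)\leq w_j,\ E_r=FE_0\}.
\]
This \emph{compactified Deligne--Lusztig variety} has dimension $d=\sum_j\ell(w_j)$. It is smooth when the Schubert varieties of the $w_j$ are smooth, for instance when every $w_j$ is a simple reflection.

Complex Hodge theory does not apply to these varieties. Its conjectural replacement in characteristic $p$ is Grothendieck's \emph{Hodge standard conjecture}~\cite{Gro}. For a smooth projective variety of dimension $d$ with an ample class $L$, it asserts that $(-1)^i\,x\cdot x\cdot L^{d-2i}>0$ for every nonzero primitive algebraic class $x$ of codimension $i\leq d/2$. We prove it in the present setting. A weight $\lambda\in\bR^n$ gives a divisor class $\lambda(E)$ on $\flags$, which is ample when $\lambda_1>\dots>\lambda_n$.

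\begin{theorem}\label{th:main}
Let $\lambda_1>\dots>\lambda_n$ satisfy
\begin{equation}\label{eq:bound}
\lambda_1-\lambda_n\leq(q-1)\min_i(\lambda_i-\lambda_{i+1}).
\end{equation}
For $q\geq n$ one may take $\lambda=(n-1,\dots,1,0)$. Let $w_1,\dots,w_r\in S_n$ and $L=\sum_{j=1}^r\varepsilon_j\lambda(E_j)$, where $0<\varepsilon_1\ll\dots\ll\varepsilon_r$.

Then the intersection cohomology of $Y=Y(w_1,\dots,w_r)$ is spanned by algebraic classes, and their real span satisfies the hard Lefschetz theorem and the Hodge--Riemann relations for $L$. In particular, if the $w_j$ are smooth, the Hodge standard conjecture holds for $(Y,L)$.
\end{theorem}

For singular $Y$, algebraic classes are the projections of cycle classes from a Bott--Samelson resolution. For $r=1$ there is no smallness condition, and the theorem covers the Pl\"ucker polarization of the variety attached to any Dyck path.

\subsection{Discussion of results}
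The Hodge standard conjecture is known in few cases, among them surfaces and abelian fourfolds~\cite{Anc}. Ito~\cite{Ito} proved it, for all $q$ and invariant polarizations, for the Coxeter variety $Y(s_1,\dots,s_{n-1})$. This is the iterated blowup of projective space along its rational linear subspaces, and it is also covered by the Hodge theory of matroids~\cite{AHK}. Orlik~\cite{Orl} showed that the cohomology of $Y(s_{i_1},\dots,s_{i_r})$ is algebraic for every word. To our knowledge the signs of the intersection forms were not known in this generality. Our method does not reach $q<n$ or arbitrary polarizations.

In the $q$-Klyachko algebra, $q$ may be any real number, and our proof rests on extending this freedom to the whole family. We construct enough cycles and compute their intersection numbers as Laurent polynomials in $v=q^{-1/2}$ (Proposition~\ref{prop:gram}). This defines a space with a bilinear form for every $v\in[0,1)$. At $v=0$ the Hodge--Riemann relations are a theorem of Elias and Williamson~\cite{EW21}. We then show that the Lefschetz forms stay nondegenerate as $v$ increases to $q^{-1/2}$. This needs a weak Lefschetz theorem at real $v$, which we obtain by reducing $v$ modulo a prime and returning to geometry.

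Several ingredients come from elsewhere. The combination of weak Lefschetz with deformation is due to McMullen~\cite{McM}, and we use the version in~\cite{EW14}. Cyclic rotation of Deligne--Lusztig varieties goes back to~\cite{DL,DMR}. Our deformation is a form of the quantum horizontal trace of Beliakova, Putyra and Wehrli~\cite{BPW}, and its fibre at $v=0$ is the space Haiman used to prove Schur positivity.

We have not proved Haiman's conjecture. Section~\ref{sec:chromatic} proves the following weaker statement, in which $\phi^\mu$ is a monomial character and $b_w$ is a Kazhdan--Lusztig basis element.

\begin{theorem}\label{th:roots}
Let $\zeta$ be a root of unity of order $e\geq2$, and let $M$ be a finite-dimensional module over the Schur algebra $S_\zeta(n,n)$, with character $\sum_\mu M_\mu\,m_\mu$. For every $w\in S_n$, the Laurent polynomial $\sum_\mu M_\mu\,\phi^\mu(b_w)$ has nonnegative coefficients. In particular, so does $\sum_{\mu_1<e}\phi^\mu(b_w)$.
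\end{theorem}

The case $\zeta=1$ would be Haiman's theorem on irreducible characters. The ungraded version is close to a conjecture of Dudas and Malle~\cite{DM} proved by Eteve~\cite{Ete}.

\section{Deligne--Lusztig varieties and Soergel bimodules}

\subsection{Some generalities}\label{sub:general}
Let $W=S_n$ and $\Gamma=GL_n(\bF_q)$. A set $J$ of simple reflections determines a subgroup $W_J$ with longest element $w_J$, and a parabolic subgroup $P_J\subset\Gamma$. We write $W_\mu$ and $P_\mu$ when $J$ has type $\mu\vdash n$.

Let $\hecke$ be the Hecke algebra over $\bZ[z^{\pm1}]$, with standard basis $H_w$ and Kazhdan--Lusztig basis $b_w$, so that $b_s=H_s+z$. Write $b_J=b_{w_J}$, and let $\pi_J=\sum_{y\in W_J}z^{2\ell(y)-\ell(w_J)}$. Let $e(b)$ be the coefficient of $H_1$ in $b$. The monomial characters are defined by $\chi^\nu=\sum_\mu K_{\nu\mu}\phi^\mu$. Thus $\phi^\mu(b_J)$ equals $\pi_J$ if $J$ has type $\mu$, and is zero otherwise. Consequently, a trace $\tau$ on $\hecke$ with values in a torsion-free module satisfies
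\begin{equation}\label{eq:trace}
\tau=\sum_\mu\tau_\mu\,\phi^\mu\qquad\text{whenever }\tau(b_J)=\pi_J\,\tau_\mu\text{ for $J$ of type $\mu$}.
\end{equation}

A \emph{word} is a sequence $\ba=(J_1,\dots,J_r)$ of sets of simple reflections, where empty letters may be deleted. Its reverse is $\bar\ba$, and $|\ba|=\sum_j\ell(w_{J_j})$. Let $Z(\ba)$ be the variety of $(E_0,\dots,E_r)$ with $\mathrm{pos}(E_{j-1},E_j)\in W_{J_j}$. Its equivariant cohomology, shifted by $|\ba|$, is a Soergel bimodule $B_\ba$ over $R=\bR[x_1,\dots,x_n]$. It has class $b_\ba=b_{J_1}\cdots b_{J_r}$ and carries an intersection form. We write tensor products over $R$ by juxtaposition, and $f^*$ for the adjoint of a morphism $f$.

Morphisms between the $B_\ba$ are generated by the following \emph{elementary} ones, already over $\bQ$~\cite{EK}:
\begin{itemize}
\item multiplication by a class $\lambda(E_j)$;
\item pullback and pushforward along the maps $Z(\ba)\to Z(\bb)$ that enlarge one letter or merge two equal adjacent letters.
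\end{itemize}
Taking adjoints exchanges pullbacks and pushforwards. There are degree zero maps $\eta_\bm\colon R\to B_{\bar\bm}B_\bm$ and $\epsilon_\bm=\eta_{\bar\bm}^*\colon B_\bm B_{\bar\bm}\to R$ satisfying the zigzag identities. For one letter $J$, the map $\eta_J$ is pushforward along $Z(\emptyset)\subset Z(J)$ followed by pullback to $Z(J,J)$. For longer words these maps are nested.

Each indecomposable bimodule $B_y$ is the image of a self-adjoint rational idempotent on a reduced word for $y$. When $y$ is smooth we use pushforward followed by pullback along the Bott--Samelson resolution.

\begin{definition}
Let $V$ be a finite-dimensional graded real vector space with a nondegenerate symmetric form pairing $V^j$ with $V^{-j}$, and let $L$ be a self-adjoint operator of degree $2$. We say $V$ is \emph{polarized of dimension $d$} by $L$ if:
\begin{itemize}
\item $V^j=0$ unless $j\equiv d\pmod 2$;
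\item $L^k\colon V^{-k}\to V^k$ is bijective for all $k\geq0$ (hard Lefschetz);
\item $(-1)^{(d-k)/2}\langle p,L^kp\rangle>0$ for all nonzero $p\in V^{-k}\cap\ker L^{k+1}$.
\end{itemize}
\end{definition}

Tensor products of polarized spaces are polarized, and dimensions add. Given hard Lefschetz, the last condition amounts to prescribing the signatures of the forms $\langle\,\cdot\,,L^k\,\cdot\,\rangle$. So being polarized is an open condition, and it persists along a path as long as hard Lefschetz holds.

We use three known results, with left and right interchanged where needed.

\begin{enumerate}
\item[(S1)] (\cite{Soe,EW14}.) $B_y$ has class $b_y$. There are no morphisms $B_x\to B_y$ of negative degree, and those of degree zero are the scalars for $x=y$ and zero otherwise. Hom spaces are free right $R$-modules, and $\Hom(B_\ba,R)$ has graded rank $e(b_\ba)$.

\item[(S2)] (\cite{EW21}.) Consider the form on $\Hom(B_u,B_xB_y)$ that pairs $f$ and $g$ of opposite degrees to the scalar $g^*f$. The quotient $V_{x,y}^u$ by its radical is the multiplicity space of $B_u$ in $B_xB_y$. It is polarized of dimension $\ell(x)+\ell(y)-\ell(u)$ by multiplication with an ample class between $B_x$ and $B_y$.

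\item[(S3)] (\cite[\S\S6.5--6.6]{EW14}.) Let $\ba=(s_1,\dots,s_r)$ be a reduced word for $w$. Let $\ba_j$ omit the $j$th letter, and let $\varphi_j\colon B_\ba\to B_{\ba_j}$ be restriction. There is a split embedding $B_w\subset B_\ba$ on which $(\varphi_j)_j$ takes values in a summand
\[
N=\bigoplus_{y<w}N_y\otimes B_y\ \subset\ \bigoplus_jB_{\ba_j},
\]
where the vector spaces $N_y$ lie in degree zero. Any combination of the intersection forms of the $B_{\ba_j}$ with positive coefficients induces on $N_y$ a definite form of sign $(-1)^{(r-1-\ell(y))/2}$.
\end{enumerate}

Statement (S3) describes the first differential of the minimal Rouquier complex, which is linear and satisfies the Hodge--Riemann relations.

\subsection{Basic properties}
Let $Y(\ba)\subset Z(\ba)$ be the locus $E_r=FE_0$. Since $dF=0$, the graph of $F$ is transversal to every $GL_n$-orbit in $\flags^2$. So $Y(\ba)$ is smooth and projective of dimension $|\ba|$. Fix a prime $\ell\nmid q$, trivialize Tate twists, and identify $\overline{\bQ}_\ell$ with $\bC$. Put
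\[
H^j(\ba)=H^{j+|\ba|}(Y(\ba),\overline{\bQ}_\ell),
\]
with the Poincar\'e form $\langle\,,\rangle$.

Soergel bimodules are equivalent to equivariant semisimple complexes on $\flags^2$, and $H(\ba)$ is the cohomology of the corresponding complex restricted to the graph of $F$. So $H$ is an additive functor on Soergel bimodules. By transversality, an elementary morphism acts by the corresponding cup product, pullback or pushforward on the varieties $Y$. Hence $H(f^*)$ is adjoint to $H(f)$, and $H(f)$ preserves the real span $A(\ba)$ of cycle classes. This defines $A(B)\subset H(B)$ for every $B$. Transversality also gives
\[
H(B_{w_1}\cdots B_{w_r})=IH^*(Y(w_1,\dots,w_r)).
\]

Put $v=q^{-1/2}$. If $\bm$ has $k$ letters, define $\rho\colon Y(\bm\ba)\to Y(\ba\bm)$ by
\[
\rho(E_0,\dots,E_{k+r})=(E_k,\dots,E_{k+r},FE_1,\dots,FE_k).
\]
This is a base change of the relative Frobenius of the last projection $Z(\bm)\to\flags$. So $\rho$ is a universal homeomorphism of degree $q^{|\bm|}$, and
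\[
\theta_\bm=v^{|\bm|}\rho^*\colon H(\ba\bm)\longrightarrow H(\bm\ba)
\]
is a $\Gamma$-equivariant isometry. Clearly $\theta_{\bm\bn}=\theta_\bm\theta_\bn$.

\begin{lemma}\label{lem:rot}
For homogeneous $g\colon B_\ba\to B_\bb$ and $u\colon B_\bm\to B_\bn$,
\[
\theta_\bn\,H(g\otimes u)=v^{-\deg u}\,H(u\otimes g)\,\theta_\bm .
\]
\end{lemma}

\begin{proof}
It suffices to treat elementary morphisms. Pullbacks commute with $\rho^*$, and a pullback $u$ has degree $|\bm|-|\bn|$. The case of pushforwards follows by taking adjoints. A divisor class on a flag of $\ba$ is unchanged by $\rho^*$, while one on a flag of $\bm$ is multiplied by $q=v^{-2}$.
\end{proof}

The next statement is due to Lusztig~\cite[Chapter 3]{Lus} in characteristic zero. We also need it modulo $\ell$.

\begin{proposition}\label{prop:char}
Let $\Bbbk$ be $\overline{\bQ}_\ell$ or $\bF_\ell$. Let $\mathcal K$ be an equivariant parity complex of $\Bbbk$-sheaves on $\flags^2$ with class $b\in\hecke$, and let $H(\mathcal K)$ be its cohomology on the graph of $F$. In the split Grothendieck group of $\Bbbk\Gamma$-modules,
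\[
\sum_j\,[H^j(\mathcal K)]\,z^{-j}=\sum_\mu\phi^\mu(b)\,\bigl[\Bbbk[\Gamma/P_\mu]\bigr].
\]
\end{proposition}

\begin{proof}
The split Grothendieck group of parity complexes is $\hecke$, and the complex of a word $\ba$ has class $b_\ba$~\cite{JMW,RW}. So the left side is a linear function of $b$, with values in a free module by the Krull--Schmidt theorem. It is a trace because $\rho^*$ is an isomorphism. The variety $Y(J)$ is a disjoint union, indexed by $\Gamma/P_J$, of flag varieties of a Levi subgroup. Hence the value at $b_J$ is $\pi_J\,[\Bbbk[\Gamma/P_J]]$. Now apply~\eqref{eq:trace}.
\end{proof}

Fix a rational flag. Let $\Gamma_0$ be its stabilizer and $\delta\in H(\emptyset)$ its indicator function. By Proposition~\ref{prop:char}, the graded dimension of $H(\mathcal K)^{\Gamma_0}$ is
\begin{equation}\label{eq:r}
r(b)\coloneqq\sum_\mu\phi^\mu(b)\,[W:W_\mu],
\end{equation}
whatever $q$ and $\Bbbk$ are. By~\eqref{eq:trace}, $r(b)$ is also the trace of left multiplication by $b$ on $\hecke$.

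\section{The Hodge--Riemann relations}

\subsection{Special cycles and their intersection numbers}
For a morphism $\gamma\colon B_\ba\to B_{\bar\bm}B_\bb B_\bm$, define
\[
C(\gamma)=H(\epsilon_\bm\otimes1)\,\theta_\bm\,H(\gamma)\colon H(\ba)\longrightarrow H(\bb).
\]
We identify $f\colon B_\bm\to B_\ba B_\bm$ with $(1\otimes f)\eta_\bm\colon R\to B_{\bar\bm}B_\ba B_\bm$. The \emph{special class} of $f$ is
\[
[f]=C(f)\delta\in A(\ba)^{\Gamma_0}.
\]
It has the same degree as $f$.

\begin{lemma}\label{lem:calculus}
The following identities hold.
\begin{enumerate}
\item $C(\gamma')C(\gamma)=C((1\otimes\gamma'\otimes1)\gamma)$, and $\theta_\bm=C(\eta_\bm\otimes1)$.
\item The adjoint of $C(\gamma)$ is $C(\gamma^\dagger)$, where $\gamma^\dagger=(1\otimes\gamma^*\otimes1)(\eta_{\bar\bm}\otimes1\otimes\eta_{\bar\bm})$.
\item If $u\colon B_\bm\to B_\bn$ and $f\colon B_\bn\to B_\ba B_\bm$, then $C(fu)=v^{\deg u}\,C((1\otimes u)f)$.
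\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $\bn$ be the auxiliary word of $\gamma'$. By Lemma~\ref{lem:rot}, $H(\gamma')$ can be moved past $\theta_\bm$, and $H(\epsilon_\bm\otimes1)$ past $\theta_\bn$, with no power of $v$. Then use $\theta_\bn\theta_\bm=\theta_{\bn\bm}$ and $\epsilon_\bn(1\otimes\epsilon_\bm\otimes1)=\epsilon_{\bn\bm}$. The formula for $\theta_\bm$ follows in the same way from a zigzag identity.

For (2), the adjoint is $H(\gamma^*)\theta_\bm^{-1}H(\eta_{\bar\bm}\otimes1)$. Lemma~\ref{lem:rot} applied to $u=\eta_{\bar\bm}$ gives $H(\eta_{\bar\bm}\otimes1)=\theta_\bm\theta_{\bar\bm}H(1\otimes\eta_{\bar\bm})$. So the adjoint is $H(\gamma^*)\theta_{\bar\bm}H(1\otimes\eta_{\bar\bm})$. A zigzag identity reduces $C(\gamma^\dagger)$ to the same expression.

For (3), slide $u$ around $\eta_\bm$ and then around $\epsilon_\bm$. This gives
\[
C(fu)=H(\epsilon_\bn\otimes1)\,H(u\otimes1)\,\theta_\bm\,H((1\otimes f)\eta_\bn).
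\]
Now apply Lemma~\ref{lem:rot} to $u$.
\end{proof}

\begin{example}\label{ex:J}
Let $\sigma\colon B_J\to B_JB_J$ be the pullback map, and let $\delta_E$ be the indicator of a rational flag $E$. Then $(1\otimes\sigma)\eta_J$ sends $\delta_E$ to the cycle $\{E_0=E\}$ on $Y(J,J,J)$. Next $\theta_J$ turns this into $v^{\ell(w_J)}\{E_1=E\}$, and $\epsilon_J$ forgets $E_1$. Therefore
\[
C(\sigma)\delta_E=v^{\ell(w_J)}\,[\text{the component of $Y(J)$ containing $E$}].
\]
In the same way, $C(1_{B_s})\delta_E$ is $v$ times the sum of the $\delta_{E'}$ with $\mathrm{pos}(E,E')\leq s$. This is the action of $b_s$ on $H(\emptyset)$ at $z=v$. By Lemma~\ref{lem:calculus}(1), $C(1_{B_\bk})$ acts as $b_\bk$ for every word $\bk$ of simple reflections.
\end{example}

Write $\overline{\Hom}(M,N)=\Hom(M,N)\otimes_R\bR$, using the right action of $R$. For $f\colon M\to BM$ and $g\colon N\to BN$ of opposite degrees, put
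\begin{equation}\label{eq:Q}
Q_v(f,g)=\sum_jv^j\,\tr\Bigl(u\mapsto g^*(1\otimes u)f\ \Big|\ \overline{\Hom}^{\,j}(M,N)\Bigr).
\end{equation}
Put $Q_v(f,g)=0$ if the degrees are not opposite. This is a Laurent polynomial in $v$ whose coefficients do not depend on $q$.

\begin{proposition}\label{prop:gram}
For $f\colon B_\bm\to B_\ba B_\bm$ and $g\colon B_\bn\to B_\ba B_\bn$, we have $\langle[f],[g]\rangle=Q_v(f,g)$ at $v=q^{-1/2}$.
\end{proposition}

\begin{proof}
We first claim that for every degree zero endomorphism $h$ of $B_\bk$,
\begin{equation}\label{eq:eval}
\langle C(h)\delta,\delta\rangle=\sum_jv^j\,\tr\bigl(\chi\mapsto\chi h\mid\overline{\Hom}^{\,j}(B_\bk,R)\bigr).
\end{equation}
Each side is a linear functional $\tau$ with $\tau(h'u)=v^{\deg u}\tau(uh')$. For the left side this is Lemma~\ref{lem:calculus}(3), and for the right side it is cyclicity of the trace. Decompose the identity of $B_\bk$ through shifted indecomposables and use (S1). This shows that such a functional is determined by its values on the idempotents defining the $B_y$. By triangularity, it is then determined by its values on the identities of words of simple reflections. There both sides equal $e(b_\bk)$ at $z=v$, by Example~\ref{ex:J} and (S1). The claim follows.

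We may assume that $f$ and $g$ have opposite degrees. By Lemma~\ref{lem:calculus}(1) and (2), $\langle[f],[g]\rangle=\langle C(h)\delta,\delta\rangle$, where $h\in\End(B_{\bar\bn}B_\bm)$ is characterized by
\[
(1\otimes h)(\eta_{\bar\bn}\otimes1)=(g^*\otimes1\otimes1)(1\otimes\eta_{\bar\bn}\otimes1)f.
\]
Identify $\chi\colon B_{\bar\bn}B_\bm\to R$ with $u=(1\otimes\chi)(\eta_{\bar\bn}\otimes1)\colon B_\bm\to B_\bn$. Then $\chi h$ corresponds to $g^*(1\otimes u)f$, so~\eqref{eq:eval} gives the result.
\end{proof}

The proof used only $v^2=1/q$. For rational morphisms it is therefore valid over $\bQ_\ell$, with either square root, whenever $q$ is a square there.

\subsection{Real values of $q$}
Let $B$ be a Soergel bimodule with a nondegenerate invariant form. For $v\in[0,1)$ define
\[
\Lambda(B)=\bigoplus_{y\in W}\Hom(B_y,BB_y),\qquad T_v(B)=\Lambda(B)/\operatorname{rad}Q_v.
\]
The space $\Lambda(B)$ is finite-dimensional in each degree. By (S1), the form $Q_v$ on it is polynomial in $v$, and
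\begin{equation}\label{eq:zero}
T_0(B_w)=\bigoplus_{y\in W}V_{w,y}^y\qquad\text{as spaces with forms}.
\end{equation}
Morphisms $\psi\colon B\to B'$ act by composition, and $Q_v(\psi f,g)=Q_v(f,\psi^*g)$. So $T_v$ is an additive functor.

An identity between Laurent polynomials that holds at all $v=q^{-1/2}$ holds identically. Hence Lemma~\ref{lem:calculus} and Proposition~\ref{prop:gram} have the following consequences for every $v\in(0,1)$.
\begin{enumerate}
\item[(T1)] The form $Q_v$ is symmetric, and $fu\equiv v^{\deg u}(1\otimes u)f$ modulo its radical. So the quotient $T_v(B)$ is unchanged if we allow all words in place of the $B_y$.
\item[(T2)] On $T_v(B)$, left multiplication by a weight on $B$ equals $v^2$ times right multiplication. This is (T1) with $u$ equal to left multiplication by that weight.
\item[(T3)] There is an isometric map $T_v(B_\ba B_\bm)\to T_v(B_\bm B_\ba)$, given by the formula for $\theta_\bm$ in Lemma~\ref{lem:calculus}(1). By symmetry, the two spaces have the same graded dimension.
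\end{enumerate}

\begin{proposition}\label{prop:flat}
If $B$ has class $b$, then $T_v(B)$ has graded dimension $r(b)$ for every $v\in[0,1)$.
\end{proposition}

\begin{proof}
For $v=0$ the space is the sum over $y$ of the multiplicity spaces of $B_y$ in $BB_y$. Its graded dimension is the trace of $b$ on $\hecke$, which is $r(b)$.

Let $v>0$. For $v=q^{-1/2}$, Proposition~\ref{prop:gram} and~\eqref{eq:r} bound the rank of $Q_v$ in each degree by the corresponding coefficient of $r(b)$. All larger minors then vanish identically, so the bound holds for every $v$. By (T3) the graded dimension is a trace on $\hecke$. By~\eqref{eq:trace} it remains to prove the opposite bound for $B=B_J$.

Consider the morphisms $p\cdot(\sigma\otimes1_{B_\bk})$, where $p\in R$ acts on the left and $\bk$ is a word of simple reflections. By Example~\ref{ex:J}, the value of $Q_v$ on two of them is
\[
v^{\ell(w_J)}\Bigl(\int pp'\Bigr)\,e(b_{\bar\bk'}\,b_J\,b_\bk)\big|_{z=v},
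\]
where the integral is over the flag variety of the Levi subgroup. This holds at $v=q^{-1/2}$, hence identically. The first pairing has graded rank $\pi_J$. The second has rank $[W:W_J]$ for every $v\neq0$, because $(h,h')\mapsto e(hh')$ is nondegenerate. So the graded rank of $Q_v$ is at least $\pi_J[W:W_J]=r(b_J)$.
\end{proof}

Thus the $T_v(B)$ form a continuous vector bundle over $[0,1)$, with a continuous nondegenerate form.

\begin{corollary}\label{cor:alg}
The space $H(B)$ is the complexification of $A(B)$, and $A(B)^{\Gamma_0}\cong T_v(B)$ for $v=q^{-1/2}$. If $T_v(B)$ is polarized by an endomorphism $L$ of $B$, then so is $A(B)$.
\end{corollary}

\begin{proof}
By Propositions~\ref{prop:gram} and~\ref{prop:flat}, the special classes span $H(B)^{\Gamma_0}$. By Proposition~\ref{prop:char}, every irreducible constituent of $H(B)$ has a nonzero $\Gamma_0$-fixed vector. So the $\Gamma$-translates of the special classes span $H(B)$. The Poincar\'e form is perfect on $H(B)$ and real on $A(B)$, which gives the first sentence.

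The kernel of $L^k$ on $A^{-k}(B)$ is a submodule with no $\Gamma_0$-fixed vector, so it is zero. Using an invariant inner product, split each primitive subspace into $\Gamma$-stable positive and negative parts. The part with the wrong sign has no fixed vector, so it is zero too.
\end{proof}

\subsection{A weak Lefschetz theorem}
A real number $v$ need not come from a finite field. After reduction modulo a suitable prime it does, and this suffices for statements about ranks.

\begin{proposition}\label{prop:weak}
Let $\ba=(s_1,\dots,s_r)$ be a reduced word, $v_0\in(0,1)$ and $k>0$. Then the map
\[
(\varphi_j)_j\colon T_{v_0}^{-k}(B_\ba)\longrightarrow\bigoplus_jT_{v_0}^{1-k}(B_{\ba_j})
\]
is injective.
\end{proposition}

\begin{proof}
For every subword $\ba'$ of $\ba$, choose homogeneous rational elements of $\Lambda(B_{\ba'})$ that give a basis of $T_{v_0}(B_{\ba'})$. Express them in terms of elementary morphisms. Suppose that $p=\sum_ic_if_i$ is a nonzero element of the kernel, written in the chosen basis.

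Take a finitely generated subring $\mathcal O\subset\bR$ that contains $v_0^{\pm1}$ and the $c_i$, and in which the following are invertible:
\begin{itemize}
\item the nonzero $c_i$, and all denominators in the chosen expressions and in the coefficients of their pairings;
\item the Gram determinants of the chosen bases at $v_0$;
\item the numbers $v_0^{2m}-1$ for $1\leq m\leq r$.
\end{itemize}
There is a homomorphism $\mathcal O\to\bF_\ell$ for some odd prime $\ell$. By Dirichlet's theorem there is a prime $q>n$ with $q\equiv v_0^{-2}$ in $\bF_\ell$. Let $v\in\bZ_\ell$ be the square root of $1/q$ that reduces to $v_0$.

We now work over this $\bF_q$. The chosen morphisms have special classes with coefficients in $\bZ_\ell$, and hence in $\bF_\ell$. By Proposition~\ref{prop:gram}, their Gram matrices are invertible modulo $\ell$. Comparing dimensions with~\eqref{eq:r}, these classes form a basis of $H^*(Y(\ba'),\bF_\ell)^{\Gamma_0}$ for every subword $\ba'$. In particular this space is even, and $F$ acts on its part of degree $2i$ by $q^i$.

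The class $\bar p=\sum_ic_i[f_i]\in H^{r-k}(Y(\ba),\bF_\ell)^{\Gamma_0}$ is nonzero. Its restriction to each divisor $Y(\ba_j)$ pairs to zero with the basis just found. So all these restrictions vanish.

The $Y(\ba_j)$ form a normal crossing divisor whose strata closures are the $Y(\ba')$. Its complement $U$ is an open Deligne--Lusztig variety, which is affine because $q>n$~\cite[9.7]{DL}. Since $\ell\nmid|\Gamma_0|$, there is a spectral sequence
\[
E_1^{a,b}=\bigoplus_{|\ba'|=r-a}H^b(Y(\ba'),\bF_\ell)^{\Gamma_0}\ \Longrightarrow\ H_c^{a+b}(U,\bF_\ell)^{\Gamma_0}.
\]
The eigenvalues $1,q,\dots,q^r$ of $F$ are distinct modulo $\ell$, so it degenerates at $E_2$. As $U$ is smooth and affine, $H^b_c(U,\bF_\ell)=0$ for $b<r$. Hence $E_2^{0,r-k}=0$. But $\bar p$ is a nonzero element of this group, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
The algebraicity statement is in Corollary~\ref{cor:alg}. We treat $r=1$ first. Let $L$ be right multiplication by $\lambda$.

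\begin{proposition}\label{prop:single}
For all $w\in W$ and $0\leq v\leq q^{-1/2}$, the space $T_v(B_w)$ is polarized of dimension $\ell(w)$ by $L$.
\end{proposition}

\begin{proof}
We use induction on $\ell(w)$. At $v=0$ the statement is (S2) together with~\eqref{eq:zero}. By Proposition~\ref{prop:flat}, it suffices to prove hard Lefschetz for each $v\in(0,q^{-1/2}]$.

Let $\ba=(s_1,\dots,s_r)$ be a reduced word for $w$, with simple roots $\alpha_1,\dots,\alpha_r$. The class of the divisor $\{E_{j-1}=E_j\}$ in $Z(\ba)$ acts on $B_\ba$ as $\varphi_j^*\varphi_j$. For every weight $\kappa$ we have
\[
\kappa(E_j)-(s_j\kappa)(E_{j-1})=\langle\kappa,\alpha_j^\vee\rangle\,\varphi_j^*\varphi_j.
\]
Telescoping gives
\begin{equation}\label{eq:chev}
\kappa(E_r)-(w\kappa)(E_0)=\sum_j\kappa_j\,\varphi_j^*\varphi_j,\qquad\kappa_j=\langle s_{j+1}\cdots s_r\kappa,\alpha_j^\vee\rangle.
\end{equation}

Take $\kappa=\sum_{m\geq0}v^{2m}w^m\lambda$, so that $\kappa-v^2w\kappa=\lambda$. By (T2), the left side of~\eqref{eq:chev} acts on $T_v(B_\ba)$ as $L$. For a simple root $\alpha$, each $\langle w^m\lambda,\alpha^\vee\rangle$ is at least $-(\lambda_1-\lambda_n)$, and strictly larger when $w^m=1$. So by~\eqref{eq:bound},
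\[
\langle\kappa,\alpha^\vee\rangle>\min_i(\lambda_i-\lambda_{i+1})-\frac{v^2}{1-v^2}(\lambda_1-\lambda_n)\geq0 .
\]
Since $\ba$ is reduced, it follows that all $\kappa_j$ are positive.

Embed $B_w$ in $B_\ba$ as in (S3), and give $N$ the form with weights $\kappa_j$. By (S3) and induction, $T_v(N)=\bigoplus_yN_y\otimes T_v(B_y)$ is polarized of dimension $r-1$ by $L$.

Suppose that $p\in T_v^{-k}(B_w)$ satisfies $L^kp=0$, with $k>0$. Then $p'=(\varphi_jp)_j\in T_v^{1-k}(N)$ is primitive, and
\[
0=Q_v(p,L^kp)=\sum_j\kappa_j\,Q_v(\varphi_jp,L^{k-1}\varphi_jp)=Q_v(p',L^{k-1}p').
\]
The last form is definite on primitive vectors, so $p'=0$. Proposition~\ref{prop:weak} then gives $p=0$. The spaces in degrees $\pm k$ have equal dimension, so $L^k$ is bijective.
\end{proof}

By Corollary~\ref{cor:alg}, this proves Theorem~\ref{th:main} for $r=1$. Now let $r\geq2$. By induction, choose $\varepsilon_2,\dots,\varepsilon_r$ that work for all sequences $(u,w_3,\dots,w_r)$, and put
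\[
L'=\sum_{j\geq2}\varepsilon_j\lambda(E_j),\qquad B'=B_{w_3}\cdots B_{w_r}.
\]
Choose homogeneous maps $f_\alpha\colon B_{u_\alpha}\to B_{w_1}B_{w_2}$ that lift bases of the spaces $V^u_{w_1,w_2}$. They identify $B_{w_1}B_{w_2}$ with $\bigoplus_uV^u_{w_1,w_2}\otimes B_u$. In these coordinates, the intersection form and the operator $\lambda(E_1)$ are matrices of morphisms between indecomposables. Their entries have degree at least zero by (S1).

Replace each $f_\alpha$ by $\varepsilon^{\deg(f_\alpha)/2}f_\alpha$, and replace $\lambda(E_1)$ by $\varepsilon\lambda(E_1)$. This multiplies every entry of degree $m$ by $\varepsilon^{m/2}$, and leaves $L'$ unchanged. As $\varepsilon\to0$, only the scalar entries survive, and these are the form and the operator of (S2). So $A(B_{w_1}B_{w_2}B')$, with its form and the operator $\varepsilon\lambda(E_1)+L'$, converges to
\[
\bigoplus_uV^u_{w_1,w_2}\otimes A(B_uB').
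\]
Each summand is polarized of dimension $\sum_j\ell(w_j)$, by (S2) and induction. Being polarized is an open condition, so any sufficiently small $\varepsilon_1>0$ works for all the finitely many sequences of length $r$.

When the $w_j$ are smooth, $A(B_{w_1}\cdots B_{w_r})$ is the real span of the cycle classes on $Y$, with its intersection form. This completes the proof.\qed

\section{Chromatic symmetric functions}\label{sec:chromatic}

\subsection{Dyck graphs}
Let $D$ be a Dyck path with Hessenberg function $h$. Write $E^i$ for the $i$-dimensional member of a flag $E$, and put
\[
Y_D=\{E\in\flags\mid F(E^i)\subset E^{h(i)}\text{ for all }i\}.
\]
This is $Y(w_D)$ for a smooth permutation $w_D$ whose length is the number of edges of the Dyck graph. By~\cite{CHSS}, $c_\mu^D(z^2)=z^{\ell(w_D)}\phi^\mu(b_{w_D})$. Combining Proposition~\ref{prop:char}, the positivity theorem of~\cite{OAI} and Theorem~\ref{th:main} gives the following.

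\begin{corollary}
For $\Bbbk=\overline{\bQ}_\ell$ or $\bF_\ell$, the $\Gamma$-module $H^{2i}(Y_D,\Bbbk)$ is a direct sum of permutation modules $\Bbbk[\Gamma/P_\mu]$, with multiplicities $[t^i]\,c_\mu^D(t)$. For $q\geq n$, the variety $Y_D$ satisfies the Hodge standard conjecture for the Pl\"ucker polarization.
\end{corollary}

\begin{example}
For the path graph, $Y_D=Y(s_1,\dots,s_{n-1})$ is Ito's variety. Let $u_i$ be the Pl\"ucker class of $E^i$, with $u_0=u_n=0$. The divisor $\{F(E^i)=E^i\}$ has class $(1+q)u_i-qu_{i-1}-u_{i+1}$. The class $u_i$ vanishes on this divisor, because $E^i$ is locally constant there. Hence
\[
(1+q)u_i^2=qu_iu_{i-1}+u_iu_{i+1},
\]
which is the $q$-Klyachko relation. On $T_v(B_{w_D})$ the same relation holds with $q$ replaced by the real number $v^{-2}$.
\end{example}

\subsection{Haiman's conjecture at roots of unity}
Haiman's conjecture~\cite[Conjecture 2.1]{Hai} says that every $\phi^\mu(b_w)$ has nonnegative, unimodal coefficients. By Proposition~\ref{prop:char}, its positivity part says that each $IH^j(Y(w))$ is a sum of modules $\bC[\Gamma/P_\mu]$. Modulo $\ell$ these modules split into fewer pieces than in characteristic zero, and this gives Theorem~\ref{th:roots}.

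\begin{proof}[Proof of Theorem~\ref{th:roots}]
Define $M$ over a finitely generated subring $\mathcal O\subset\bC$ containing $\zeta$, with free weight spaces. Choose a homomorphism $\mathcal O\to\bF_\ell$ with $\ell$ large, and a prime $q$ congruent to the image of $\zeta$.

Put $\mathbb P=\bigoplus_\alpha\bF_\ell[\Gamma/P_\alpha]$, summed over weak compositions $\alpha$ of $n$ with $n$ parts. The reduction of $S_\zeta(n,n)$ is $S=\End_\Gamma(\mathbb P)$~\cite{BLM}. Let $\overline M$ be the reduction of $M$. The function
\[
N\longmapsto\dim\bigl(\Hom_\Gamma(\mathbb P,N)\otimes_S\overline M\bigr)
\]
on $\bF_\ell\Gamma$-modules is nonnegative and additive on direct sums. It sends $\bF_\ell[\Gamma/P_\mu]$ to $M_\mu$.

For all $\ell$ beyond a bound depending only on $n$, the indecomposable parity complex attached to $w$ has class $b_w$~\cite{JMW,RW}. Applying the function above to Proposition~\ref{prop:char} for this complex proves the first assertion.

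For the second, take for $M$ the degree $n$ part of the quantum symmetric algebra modulo the $e$th powers of its generators~\cite{Don}. Its character is $\sum_{\mu_1<e}m_\mu$.
\end{proof}

The argument cannot give the full conjecture, since $m_\mu$ is in general not the character of a module. For example, $m_{21}$ is not one for any $\zeta$.

\begin{thebibliography}{99}
\bibitem{AHK} K.~Adiprasito, J.~Huh and E.~Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. 188 (2018).
\bibitem{Anc} G.~Ancona, \emph{Standard conjectures for abelian fourfolds}, Invent. Math. 223 (2021).
\bibitem{BLM} A.~Beilinson, G.~Lusztig and R.~MacPherson, \emph{A geometric setting for the quantum deformation of $GL_n$}, Duke Math. J. 61 (1990).
\bibitem{BPW} A.~Beliakova, K.~Putyra and S.~Wehrli, \emph{Quantum link homology via trace functor I}, Invent. Math. 215 (2019).
\bibitem{BC} P.~Brosnan and T.~Chow, \emph{Unit interval orders and the dot action on the cohomology of regular semisimple Hessenberg varieties}, Adv. Math. 329 (2018).
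\bibitem{CHSS} S.~Clearman, M.~Hyatt, B.~Shelton and M.~Skandera, \emph{Evaluations of Hecke algebra traces at Kazhdan--Lusztig basis elements}, Electron. J. Combin. 23 (2016).
\bibitem{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).
\bibitem{DMR} F.~Digne, J.~Michel and R.~Rouquier, \emph{Cohomologie des vari\'et\'es de Deligne--Lusztig}, Adv. Math. 209 (2007).
\bibitem{Don} S.~Donkin, \emph{The $q$-Schur algebra}, Cambridge University Press, 1998.
\bibitem{DM} O.~Dudas and G.~Malle, \emph{Decomposition matrices for low-rank unitary groups}, Proc. Lond. Math. Soc. 110 (2015).
\bibitem{EK} B.~Elias and M.~Khovanov, \emph{Diagrammatics for Soergel categories}, Int. J. Math. Math. Sci. (2010).
\bibitem{EW14} B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. 180 (2014).
\bibitem{EW21} B.~Elias and G.~Williamson, \emph{Relative hard Lefschetz for Soergel bimodules}, J. Eur. Math. Soc. 23 (2021).
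\bibitem{Ete} A.~Eteve, \emph{Tilting representations of finite groups of Lie type}, preprint.
\bibitem{Gro} A.~Grothendieck, \emph{Standard conjectures on algebraic cycles}, in Algebraic Geometry (Bombay, 1968), Oxford University Press, 1969.
\bibitem{GP} M.~Guay-Paquet, \emph{A second proof of the Shareshian--Wachs conjecture, by way of a new Hopf algebra}, arXiv:1601.05498.
\bibitem{Hai} M.~Haiman, \emph{Hecke algebra characters and immanant conjectures}, J. Amer. Math. Soc. 6 (1993).
\bibitem{Hik} T.~Hikita, \emph{A proof of the Stanley--Stembridge conjecture}, arXiv:2410.12758.
\bibitem{Ito} T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. 159 (2005).
\bibitem{JMW} D.~Juteau, C.~Mautner and G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem{Lus} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Princeton University Press, 1984.
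\bibitem{McM} P.~McMullen, \emph{On simple polytopes}, Invent. Math. 113 (1993).
\bibitem{McN1} K.~McNulty, \emph{A proof of Haiman's conjecture for hook shapes}, arXiv:2612.11330.
\bibitem{McN2} K.~McNulty, \emph{Haiman's conjecture for $n\leq10$: Kazhdan--Lusztig positivity of monomial immanants}, arXiv:2610.41555.
\bibitem{NT21} P.~Nadeau and V.~Tewari, \emph{A $q$-deformation of an algebra of Klyachko and Macdonald's reduced word identity}, preprint, 2021.
\bibitem{NT22} P.~Nadeau and V.~Tewari, \emph{Down-up algebras and chromatic symmetric functions}, arXiv:2208.04175.
\bibitem{OAI} OpenAI, \emph{Elementary positivity of chromatic quasisymmetric functions}, preprint, 2026.
\bibitem{Orl} S.~Orlik, \emph{The cohomology of Deligne--Lusztig varieties for the general linear group}, Res. Math. Sci. 5 (2018).
\bibitem{RW} S.~Riche and G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque 397 (2018).
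\bibitem{ShWa} J.~Shareshian and M.~Wachs, \emph{Chromatic quasisymmetric functions}, Adv. Math. 295 (2016).
\bibitem{Soe} W.~Soergel, \emph{Kazhdan--Lusztig-Polynome und unzerlegbare Bimoduln \"uber Polynomringen}, J. Inst. Math. Jussieu 6 (2007).
\end{thebibliography}

\end{document}
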